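\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,geometry,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbf A}\newcommand{\bD}{\mathbf D}
\newcommand{\bF}{\mathbf F}\newcommand{\bE}{\mathbf E}
\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}\newcommand{\lsa}{\lessapprox}
\newcommand{\Xin}{X^{\mathrm{in}}}\newcommand{\Xout}{X^{\mathrm{out}}}

\begin{document}
\title[Radiation and endless vortex collisions]
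{Radiation and endless vortex collisions in the self-dual abelian Higgs model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite-energy solutions of the planar abelian Higgs equations
at critical coupling whose vortices follow any prescribed path in the
moduli space, for all positive times and up to a change of clock. The
degree is arbitrary, no symmetry is imposed, and the solution is an
arbitrarily small perturbation of the moving vortex. In every degree
$N\ge2$, a single solution approaches each static $N$-vortex along some
sequence of times. Its vortices separate beyond every bound and merge again
infinitely often. This disproves soliton resolution in the energy class
for this model, even if the number of solitons may change and their
profiles may vary in a compact set. The vortices are steered by the
quadratic impulses of incoming Klein--Gordon packets. Quantization of the
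magnetic flux makes impulses available in every direction.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We show that soliton resolution fails for the abelian Higgs equations at
critical coupling,
\begin{equation}\label{ah}
 \bD^\mu\bD_\mu\Phi+\tfrac12(1-|\Phi|^2)\Phi=0,\qquad
 \partial^\mu\bF_{\mu\nu}+\Im(\bar\Phi\,\bD_\nu\Phi)=0,
\end{equation}
on $\R^{1+2}$ with signature $(-,+,+)$. Here $\Phi$ is complex, $\bA$ is a
real one-form, $\bD_\mu=\partial_\mu-i\bA_\mu$ and $\bF=d\bA$. The conserved
energy is
\[
 E=\frac12\int_{\R^2}\Big(\sum_\mu|\bD_\mu\Phi|^2+\sum_{\mu<\nu}\bF_{\mu\nu}^2
      +\tfrac14(1-|\Phi|^2)^2\Big)dx .
\]
Regular solutions are global \cite{BM}, and small disturbances of the vacuum
$|\Phi|=1$ are Klein--Gordon waves of mass one.

In degree $N\ge1$ the energy is at least $\pi N$ \cite{Bog}. Taubes found
all minimizers \cite{Tau,JT}. Identify $\R^2$ with $\C$, and for $q\in\C^N$
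let $P_q(x)=x^N+q_1x^{N-1}+\dots+q_N$. There is a unique smooth $h_q$ with
\begin{equation}\label{taubes}
 \Delta h_q=\tfrac12\big(1-|P_q|^2e^{-2h_q}\big),\qquad
 |P_q|e^{-h_q}\to1\quad(|x|\to\infty).
\end{equation}
Up to gauge, the static $N$-vortices are
\[
 \phi_q=P_qe^{-h_q},\qquad A_q=(-\partial_2h_q,\partial_1h_q).
\]
The vortices sit at the roots of $P_q$. We put $W_q=1-|\phi_q|^2$.

The soliton resolution conjecture predicts that a finite-energy solution
splits into diverging traveling waves and a free wave
\cite{Tao,Jen}. To avoid any dependence on the gauge or on the precise
formulation, we test it on $|\Phi|$, where the free wave is asymptotically
invisible. We say that a solution \emph{resolves} if
\begin{equation}\label{resolve}
 \sup_{x_0\in\R^2}\Big\|1-|\Phi(t)|^2-\sum_{i=1}^{n(t)}U_{i,t}(\cdot-x_i(t))
 \Big\|_{L^2(|x-x_0|<1)}\longrightarrow0\qquad(t\to\infty),
\end{equation}
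where $n(t)$ is bounded, $\min_{i\ne l}|x_i(t)-x_l(t)|\to\infty$, and all
$U_{i,t}$ lie in one compact subset of $C_0(\R^2)\setminus\{0\}$. The usual
statement, with a fixed list of boosted static solutions, gives
\eqref{resolve} with a finite set of profiles.

To a curve $\xi(t)\in\C^N$ we attach the moving vortex
$(A,\phi)=(A_\xi,\phi_\xi)$. It is completed in
Proposition~\ref{p:geom} by a component $A_0$, linear in $\xi'$, for which
Gauss's law holds. We write
\[
 \bA=A+a,\qquad \Phi=\phi+\psi,\qquad w=(a_0,a_1,a_2,\psi).
\]
The derivative $D_\mu$ acts as $\partial_\mu-iA_\mu$ on $\psi$ and as
$\partial_\mu$ on $a$. Sobolev norms of $w$ are formed with $D_1,D_2$. We fix
an integer $s\ge5$ and set $\cH=H^s\times H^{s-1}$. For a real function
$\chi$, let
\[
 S_q\chi=(0,\partial_2\chi,-\partial_1\chi,\phi_q\chi).
\]

\begin{theorem}[Main Theorem]\label{main}
Let $N\ge1$ and $\delta>0$, and let $\gamma:[0,\infty)\to\C^N$ be locally
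Lipschitz. There are a classical solution of \eqref{ah} on
$[0,\infty)\times\R^2$, a $C^2$ curve $\xi$, a continuous nondecreasing
surjection $\sigma:[0,\infty)\to[0,\infty)$, and a real solution $\chi_+$ of
$(\partial_t^2-\Delta+1)\chi_+=0$ with data in $H^{s+1}\times H^s$, such that
\begin{equation}\label{small}
 E<\pi N+\delta,\qquad
 \sup_{t\ge0}\Big(\|(w,D_tw)\|_{\cH}+|\xi(t)-\gamma(\sigma(t))|\Big)\le\delta,
\end{equation}
and, as $t\to\infty$,
\begin{gather}
 \|(w,D_tw)-(S_\xi\chi_+,S_\xi\partial_t\chi_+)\|_{\cH}\longrightarrow0,
 \label{scatter}\\
 \big\|1-|\Phi(t)|^2-W_{\xi(t)}\big\|_\infty
 +|\xi(t)-\gamma(\sigma(t))|+t|\xi'(t)|\longrightarrow0 .\label{shadow}
\end{gather}
If $N\ge2$ and $\gamma([T,\infty))$ is dense in $\C^N$ for every $T$, this
solution does not resolve.
\end{theorem}

\begin{remark}[Infinitely many collisions]
For such a dense path, every $W_q$ is a uniform limit of $1-|\Phi(t_n)|^2$
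along some sequence $t_n\to\infty$. In particular, the vortices merge into
the radial $N$-vortex along one sequence, and their mutual distances diverge
along another. Since $\gamma(0)$ is arbitrary, such solutions start
arbitrarily close to every static $N$-vortex.
\end{remark}

\begin{remark}[Scope]
The data have finite energy but are not well localized: the $j$th packet
starts at a distance comparable to $2^j$ and has energy roughly $2^{-j}$.
We make no claim about rapidly decaying data, generic data, or other
couplings. The theorem is compatible with resolution along one sequence of
times.
\end{remark}

\subsection{Related results and the role of the moduli space}
Manton \cite{Man} proposed that slow self-dual solitons follow geodesics in
their moduli space. Stuart \cite{Stu} proved this for vortices with speed
$\epsilon$, over times of order $1/\epsilon$. Gustafson and Sigal \cite{GS}
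derived effective dynamics for widely separated vortices, also on finite
intervals. For infinite times, L\"uhrmann, Palacios, Pusateri, Schlag and
Shahshahani \cite{LPPSS} prove asymptotic stability of the degree-one vortex
under equivariant perturbations that are small in a weighted norm. Zhao
\cite{Zh1} proves convergence to a vortex for the gradient flow near the
minimal energy, and records in \cite{Zh2} the folklore expectation that
self-dual vortices are asymptotically stable. Theorem~\ref{main} shows that,
for \eqref{ah} and unweighted perturbations, nothing constrains the route
taken through the moduli space.

The closest work is that of Chen, Holmer and Shen \cite{CHS} on the
energy-critical wave equation in dimension five; see \cite{CHS3} for
dimension three. They use radiation to move a stationary core back and forth
in a small neighborhood of one state. They then propose a form of soliton
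resolution with a fixed number of solitons, each varying in a family that is
compact modulo translations and dilations. Earlier, Engelstein and Mendelson
\cite{EM} found nonunique bubbles for wave maps into a specially designed
target. These examples concern the shape of one soliton. In ours the
grouping into solitons never settles, and no compact family of profiles is
enough. We know of no earlier counterexample for \eqref{ah}.

We take the main mechanism from \cite{CHS}. A packet of amplitude $\eta$
changes the velocity of the core by $\eta^2$. Waiting a time of order
$\eta^{-2}$ turns this into a displacement, so summable amplitudes can
produce unending motion. We also borrow from that paper the passage to line
integrals at high frequency, the use of disjoint frequency bands, and a
fixed point that imposes prescribed endpoints.

The analysis in \cite{CHS} rests on local energy decay near a fixed state.
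Our paths are unbounded, and vortices have internal modes that vary with
$q$. We therefore solve backward in time, as in the multi-soliton
constructions of Merle \cite{Mer} and Martel \cite{Mar}, using only a spectral
gap that is uniform in $q$. This requires an accurate description of the
radiation. We obtain it from Shatah's normal form \cite{Sha} and the
classical expansion of Klein--Gordon waves along hyperboloids
\cite[Chapter~7]{Hor}. The gauge is the one named after Stuart in
\cite{LPPSS}. The reduction of one family of linear waves to a scalar
operator is known from the study of vortex shape modes \cite{AGMM}.

\subsection{Outline of the proof}
There are four steps.
\begin{enumerate}[label=(\arabic*),leftmargin=*,itemsep=0.7ex]
\item\textbf{Impulses in every direction.}
If $\chi_{tt}+(-\Delta+|\phi_q|^2)\chi=0$, then $S_q\chi$ solves the
linearized equations. Its impulse in a direction $e\in\C^N$ is
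$\frac12\iint\partial_eW_q\,\chi_t^2$. For a narrow fast packet this is a line
integral of $\partial_eW_q$. Since $\int W_q=4\pi N$ for all $q$, these line
integrals take both signs (Sections~\ref{s:geom}--\ref{s:packets}).
\item\textbf{A correction of size $o(1/t)$.}
A packet of amplitude $\eta_j=(j2^j)^{-1/2}$ meets the vortices at time
$T_j=2^j$. We remove the quadratic and cubic interactions of the packets. An
energy estimate then leaves an error of size $o(1/t)$, whose force is smaller
than that of the packets (Sections~\ref{s:far}--\ref{s:field}).
\item\textbf{Prescribed positions.}
Between $T_j$ and $T_{j+1}$ the core can move by $T_j\eta_j^2=1/j$, and
$\sum1/j=\infty$. Schauder's theorem selects packets for which $\xi(T_j)$ runs
along $\gamma$ (Section~\ref{s:finite}).
\item\textbf{The global solution and the obstruction.}
We pass to infinite time and recover the gauge condition
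(Section~\ref{s:global}). The limit profiles are not precompact modulo
translations, which excludes \eqref{resolve} (Section~\ref{s:obs}).
\end{enumerate}

\section{Main propositions and proof of Theorem~\ref*{main}}\label{s:props}

All inner products are real, $\Box=\partial_t^2-\Delta$, and
$H_q=-\Delta+|\phi_q|^2$. Put
\[
 \bE_\nu=-\partial^\mu\bF_{\mu\nu}-\Im(\bar\Phi\bD_\nu\Phi),\qquad
 \bE_\Phi=-\bD^\mu\bD_\mu\Phi-\tfrac12(1-|\Phi|^2)\Phi .
\]
We first solve the gauge-fixed system
\begin{equation}\label{gf}
 \bE_\nu=\partial_\nu\cC,\qquad \bE_\Phi=i\Phi\,\cC,\qquad
 \cC:=\partial^\mu a_\mu-\Im(\bar\phi\psi),
\end{equation}
and show afterwards that $\cC=0$. In Section~\ref{s:expand} we rewrite
\eqref{gf} as
\begin{equation}\label{weq}
 D_t\big(D_tw+Z_\xi[\xi']\big)+L_\xi w+Kw+\cN(w)=0 .
\end{equation}
The zero modes $Z$ are defined below. With $j,l\in\{1,2\}$, the other terms
are
\begin{align*}
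 Lw&=\big(Ha_0,\ Ha_j+2\Im(\overline{D_j\phi}\,\psi),\
       -D_lD_l\psi+2ia_lD_l\phi+\tfrac12(3|\phi|^2-1)\psi\big),\\
 Kw&=\big(2\Im(\overline{D_t\phi}\,\psi),\,0,\,0,\,-2ia_0D_t\phi\big),\\
 \cN_\nu&=a_\nu\big(2\Re(\bar\phi\psi)+|\psi|^2\big)-\Im(\bar\psi D_\nu\psi),\\
 \cN_\psi&=2ia^\mu D_\mu\psi+\bar\phi\psi^2
       +\big(\tfrac12|\psi|^2+a^\mu a_\mu\big)(\phi+\psi).
\end{align*}
We write $\cN^{(2)}$ for the quadratic part of $\cN$, and
$G^*w=-\partial_la_l+\Im(\bar\phi\psi)$. Derivatives $\partial_e$ in the
parameter $q$ are real directional derivatives.

\begin{proposition}[Geometry of the vortex family]\label{p:geom}
There are smooth real functions $\alpha_q[e](x)$, real-linear in $e\in\C^N$,
with the following properties. Set
\[
 Z_q[e]=\big(0,\ \partial_eA_q-\nabla\alpha_q[e],\
        (\partial_e-i\alpha_q[e])\phi_q\big),\qquad A_0=\alpha_\xi[\xi'].
\]
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
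\item Locally uniformly in $q$, all $(q,x)$-derivatives of
$\phi_q,A_q,\alpha_q$ are bounded, and those of $W_q,D_j\phi_q,Z_q$ decay
exponentially in $x$. The covariant $x$-derivatives of $\phi_q$ are bounded
uniformly in $q\in\C^N$.
\item $Z_q$ is an isomorphism onto $\ker L_q$, and $G^*Z_q=0$. If $\Pi_q$ is
the orthogonal projection onto this kernel and $M_q=L_q+\Pi_q$, then
$\la M_q^nw,w\ra\asymp_n\|w\|_{H^n}^2$, uniformly in $q\in\C^N$.
\item We have $L_qS_q=S_qH_q$, $\Pi_qS_q=0$, $G^*S_q=0$, and
\begin{equation}\label{force}
 -\la\cN^{(2)}(S_q\chi),Z_q[e]\ra=\frac12\int\partial_eW_q\;\chi H_q\chi\,dx .
\end{equation}
\item If $e\ne0$, then $\partial_eW_q\not\equiv0$ and $\int\partial_eW_q\,dx=0$.
\end{enumerate}
\end{proposition}

Let $g_q(e,e')=\la Z_q[e],Z_q[e']\ra$. Fix a smooth nondecreasing $\theta$
with $\theta(t)=0$ for $t\le-1$ and $\theta(t)+\theta(-t)=1$.

\begin{proposition}[Radiation family]\label{p:packets}
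Let $R\ge1$. For $|q|\le R$ and $z\in\C^N$ with $|z|\le4$, there is a real
solution $X=X_{q,z}$ of $X_{tt}+H_qX=0$ such that
\begin{gather}
 X=\theta(t)\Xout+\theta(-t)\Xin+X^{\loc},\label{split}\\
 \frac12\iint\partial_eW_q\;XH_qX\,dx\,dt=g_q(z,e)\qquad(e\in\C^N).\label{impulse}
\end{gather}
Here $X^{\loc}$ is a Schwartz function on $\R^{1+2}$, while $\Xin$ and $\Xout$
solve $(\Box+1)X=0$ with Fourier data in $C_c^\infty(2\le|k|\le C_R)$. The three
terms depend continuously on $z$, and their seminorms are bounded in terms of
$R$.
\end{proposition}

We now fix the parameters. The proof uses finitely many of the seminorms in
these two propositions, together with $C_R$ and $\|g_q^{-1}\|$. Let $C(R)$
bound all of them for $|q|\le R$. Choose $R_j\to\infty$ nondecreasing and so
slowly that $C(R_j)\le\log j$ for large $j$. For $j\ge j_0$ set
\[
 T_j=2^j,\qquad I_j=[T_j,T_{j+1}],\qquad
 \eta_j^2=\frac1{jT_j},\qquad d_j=\frac1{j^{3/4}T_j}.
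\]
Take $j_0$ large and $\sigma_{j_0}=0$. Let $\sigma_{j+1}\le\sigma_j+1$ be maximal
such that $\gamma$ has length at most $1/j$ on $[\sigma_j,\sigma_{j+1}]$ and
$|\gamma|\le R_j-1$ on $[0,\sigma_{j+1}]$. Then $\sigma_j\to\infty$. Otherwise the
length would equal $1/j$ for all large $j$, although $\gamma$ is locally
Lipschitz. We put $q_j=\gamma(\sigma_j)$.

On $I_j$ we write $U\lsa V$ for $U\le C(\log j)^CV$. The symbol $o(1)$ denotes
a quantity that tends to zero as $j_0\to\infty$, uniformly in $j\ge j_0$.
Constants are independent of $j_0$, of the final time, and of the path and
controls below. For controls $z=(z_j)$ with $|z_j|\le4$, let $X_j=X_{q_j,z_j}$ be
taken from the family with $R=R_j$, and put
\[
 \chi(t)=\sum_j\eta_jX_j(t-T_j).
\]
On $I_j$ we use the two envelopes
\begin{align*}
 m(t)&=T_j^{-1}+\eta_j\big(\la t-T_j\ra^{-1}+\la t-T_{j+1}\ra^{-1}\big),\\
 \ell(t)&=T_j^{-4}+\eta_j\big(\la t-T_j\ra^{-4}+\la t-T_{j+1}\ra^{-4}\big).
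\end{align*}

\begin{proposition}[Finite time intervals]\label{p:finite}
Let $j_0$ be large and $n>j_0+1$. There are controls $(z_j)_{j_0<j<n}$, a curve
$\xi$, and a solution $w$ of \eqref{weq} on $[T_{j_0},T_n]$ such that
$\xi(T_j)=q_j$ and, on each $I_j$,
\begin{equation}\label{bounds}
 \begin{gathered}
 |\xi'|\le d_j,\qquad
 \|(w,D_tw)-(S_\xi\chi,S_\xi\chi_t)\|_{\cH}+\|w\|_\infty\lsa m,\\
 \|(w,D_tw)\|_{\cH}+\int_{I_j}\|w\|_\infty\,dt=o(1).
 \end{gathered}
\end{equation}
On compact intervals, $\xi$ is bounded in $C^{2,1}$ uniformly in $n$.
\end{proposition}

\begin{proposition}[Infinite time]\label{p:global}
For large $j_0$ there are controls $(z_j)_{j>j_0}$, a $C^2$ curve $\xi$ with
$\xi(T_j)=q_j$, and a classical solution of \eqref{ah} on
$[T_{j_0},\infty)\times\R^2$ that satisfies \eqref{bounds}.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the solution of Proposition~\ref{p:global}, and let $\sigma$ be piecewise
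linear with $\sigma(T_j)=\sigma_j$. On $I_j$ we have
$|\xi-\gamma\circ\sigma|\le2j^{-3/4}$ and $t|\xi'|\le2j^{-3/4}$. Together with
\eqref{bounds}, this gives \eqref{shadow}. For large $j_0$ it also gives
\eqref{small}; the energy bound follows from \eqref{bogo} below. Put
$\chi_+=\sum_j\eta_j\Xout_j(t-T_j)$. By \eqref{split}, each term of
$\chi-\chi_+$ tends to zero in $H^{s+1}\times H^s$ as $t\to\infty$, and the $j$th
term is $\lsa\eta_j$ at all times. Dominated convergence and \eqref{bounds}
give \eqref{scatter}. We translate $T_{j_0}$ to zero. The last assertion of
the theorem is proved in Section~\ref{s:obs}.
\end{proof}

\section{Geometry of the vortex family}\label{s:geom}

We use the following known facts. The vortices satisfy
\begin{equation}\label{selfdual}
 (D_1+iD_2)\phi=0,\quad F_{12}=\tfrac12W,\quad 0\le W\le1,\quad \int W\,dx=4\pi N,
\end{equation}
and $W$ and $D_j\phi$ decay exponentially \cite[Chapter~III]{JT}. The $L^2$
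solutions of the linearized first-order equations that are orthogonal to the
gauge directions form a real space of dimension $2N$ \cite{Wei,Stu}.

\subsection{Uniform bounds and tangent vectors}
On a disc of radius two choose a Coulomb gauge. Since $|F_{12}|\le\frac12$ and
$|\phi|\le1$, elliptic bootstrapping in \eqref{selfdual} bounds all derivatives
of $A$ and $\phi$ on the concentric unit disc, independently of $q$ and of the
center. Hence covariant derivatives of $\phi$ are uniformly bounded, and
Sobolev, product and elliptic estimates hold with constants independent of
$q$.

The set $\{W>\frac12\}$ has measure at most $8\pi N$. Therefore
\[
 \|f\|_2^2\le2\int|\phi|^2f^2+(8\pi N)^{1/2}\|f\|_4^2,\qquad
 \|f\|_4^2\lesssim\|f\|_2\|\nabla f\|_2,
\]
and $H_q\ge c_N>0$ for all $q$. In particular, $H_q$ is invertible on Sobolev
spaces with a small exponential weight.

Locally in $q$, write $h_q$ as a smooth function that equals $\log|P_q|$ for
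large $|x|$, plus an exponentially decaying remainder. The linearization of
\eqref{taubes} is $-H_q$. By the implicit function theorem, the remainder is
smooth in $q$ in the weighted spaces. Define $\Theta_e$ by
\[
 H_q\Theta_e=\bar\phi\,e^{-h}\partial_eP,\qquad
 \Theta_e-\partial_eP/P\ \text{ decays exponentially}.
\]
This is possible because $\partial_eP/P$ is holomorphic for large $|x|$, where
the right side equals $|\phi|^2\partial_eP/P$. Differentiating \eqref{taubes}
gives $\Re\Theta_e=\partial_eh$. We set $\alpha[e]=\Im\Theta_e$. Then
\begin{align*}
 (\partial_e-i\alpha)\phi&=e^{-h}\partial_eP-\phi\,\Theta_e,\\
 \partial_eA-\nabla\alpha&=(-\partial_2\Re\Theta_e-\partial_1\Im\Theta_e,\
                \partial_1\Re\Theta_e-\partial_2\Im\Theta_e).
\end{align*}
Both expressions vanish when $\Theta_e$ is replaced by $\partial_eP/P$. This
proves (i). The imaginary part of the equation for $\Theta_e$ is $G^*Z[e]=0$.

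If $\partial_eW\equiv0$, then $\Re(\partial_eP/P)=\partial_eh$ is smooth. The
rational function $\partial_eP/P$ then has no poles and vanishes at infinity,
so $e=0$. The identity $\int\partial_eW=0$ follows from \eqref{selfdual}. This
proves (iv). Since $\partial_eW=-2\Re(\bar\phi\,Z[e]_\psi)$, the map $Z$ is
injective.

\subsection{Expansion of the equations}\label{s:expand}
Substituting $\bD=D-ia$ gives
\begin{align*}
 \bE_\nu-\partial_\nu\cC&=\bE_\nu^0+\Box a_\nu+|\Phi|^2a_\nu
   +2\Im(\overline{D_\nu\phi}\,\psi)-\Im(\bar\psi D_\nu\psi),\\
 \bE_\Phi-i\Phi\cC&=-D^\mu D_\mu\Phi+2ia^\mu D_\mu\Phi+i\Phi\Im(\bar\phi\psi)
   +a^\mu a_\mu\Phi-\tfrac12(1-|\Phi|^2)\Phi .
\end{align*}
Here $\bE^0$ is $\bE$ evaluated on the moving vortex. For that field,
$(0,F_{01},F_{02},D_t\phi)=Z[\xi']$ and $\bE_0^0=-G^*Z[\xi']=0$. The static
equations then give $\bE^0=D_t(Z[\xi'])$. Sorting the remaining terms by their
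degree in $w$ yields \eqref{weq}.

\subsection{Factorization and the force}
In this subsection $a_0=0$. Bogomolny's identity writes the static energy of
$(A+a,\phi+\psi)$ as
\begin{equation}\label{bogo}
 \pi N+\tfrac12\|\cD w+\mathcal Q(w)\|_2^2,
\end{equation}
where
\begin{align*}
 \cD w&=\big((D_1+iD_2)\psi-i(a_1+ia_2)\phi,\
        \partial_1a_2-\partial_2a_1+\Re(\bar\phi\psi)\big),\\
 \mathcal Q(w)&=\big(-i(a_1+ia_2)\psi,\ \tfrac12|\psi|^2\big).
\end{align*}
The static part of $\bE$ is the gradient of this energy. With
$Gf=(\nabla f,i\phi f)$, the spatial block of $L$ is therefore
$\cD^*\cD+GG^*$. A computation using \eqref{selfdual} gives
\begin{gather*}
 \cD G=0,\qquad G^*G=H,\qquad \cD^*(0,f)=Sf,\qquad \cD Sf=(0,Hf),\qquad G^*S=0,\\
 \cD\cD^*=\operatorname{diag}\big(-D_lD_l+\tfrac12(1+|\phi|^2),\ H\big).
\end{gather*}
Thus $(\cD,G^*)$ times its adjoint is block diagonal and at least
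$\min(c_N,\frac12)$. The same lower bound holds for $L$ on $(\ker L)^\perp$,
including the block $H$ that acts on $a_0$.

The vectors $Z[e]$ are tangent to the solutions of \eqref{selfdual}, so
$\cD Z=0$. By the dimension count they span $\ker L$. Hence $M_q$ is uniformly
positive. Elliptic estimates bound $\Pi_q:L^2\to H^n$ uniformly and give (ii).

The displayed identities also give $LS=SH$ and
$\la S\chi,Z\ra=\la(0,\chi),\cD Z\ra=0$. Finally, $\cC$ vanishes on $S\chi$. So
$\la\cN^{(2)}(S\chi),Z[e]\ra$ is the derivative of the cubic term
$\la\cD w,\mathcal Q(w)\ra$ of \eqref{bogo}, at $w=S\chi$ and in the direction
$Z[e]$. Since $\cD Z=0$ and $\cD S\chi=(0,H\chi)$, it equals
\[
 \int H\chi\cdot\chi\,\Re(\bar\phi\,Z[e]_\psi)\,dx
 =-\frac12\int\partial_eW\,\chi H\chi\,dx .
\]
This proves Proposition~\ref{p:geom}.

\section{Packets and their impulses}\label{s:packets}

We prove Proposition~\ref{p:packets}. Constants in this section depend on $R$.

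\subsection{Scattering solutions}
For $\omega\in\mathbb S^1$, a function $b$ with $\hat b\in C_c^\infty$, and small
$\lambda>0$, let
\[
 \Xin=\Re\big(\lambda\,e^{-it\la\nabla\ra}(e^{i\omega\cdot x/\lambda}b)\big).
\]
Its temporal frequencies lie in two bands of bounded width about
$\pm1/\lambda$. Let $\mathsf R(\tau)=(1-\Delta-(\tau+i0)^2)^{-1}$. We use the
high-energy resolvent estimate \cite{Ag}
\[
 \|\la x\ra^{-1}\mathsf R(\tau)\la x\ra^{-1}\|_{L^2\to L^2}\lesssim|\tau|^{-1},
 \qquad|\tau|\ge2 .
\]
For small $c>0$, the operator $W_q\mathsf R(\tau)$ on $e^{-c|x|}L^2$ thus has
norm $O(\lambda)$ on the bands. It is smooth in $\tau$, because the
$\tau$-derivatives of the resolvent kernel grow at most polynomially in space.
With hats denoting $\int e^{i\tau t}(\cdot)\,dt$, we define
\[
 \hat F=(1-W_q\mathsf R(\tau))^{-1}W_q\widehat{\Xin},\qquad
 X=\Xin+\int_{-\infty}^t\frac{\sin((t-t')\la\nabla\ra)}{\la\nabla\ra}F(t')\,dt'.
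\]
The function $\hat F$ is smooth and compactly supported in $\tau$. By elliptic
regularity, $F$ is Schwartz on $\R^{1+2}$. We have
$\hat X=\widehat{\Xin}+\mathsf R\hat F$, so $F=W_qX$ and $X_{tt}+H_qX=0$. Both
functions are real.

Define $\Xout$ by the formula for $X$ with the integral taken over $\R$. The
Fourier data of $\Xout-\Xin$ are smooth multiples of the space-time Fourier
transform of $F$ at $(\pm\la k\ra,k)$. They are therefore smooth and supported
in an annulus with $|k|\ge2$. The Klein--Gordon propagator acts on Schwartz
functions with polynomial growth in time. Hence $X-\Xin$ is Schwartz on
$t\le1$, and $X-\Xout$ is Schwartz on $t\ge-1$. This proves \eqref{split}, with
bounds uniform in $|q|\le R$.

\subsection{The line integral}
Integration by parts in $t$ turns the left side of \eqref{impulse} into
\[
 \mathcal J_q(X)[e]=\frac12\iint\partial_eW_q\,X_t^2\,dx\,dt .
\]
Since $\la\omega/\lambda+k\ra=\lambda^{-1}+\omega\cdot k+O(\lambda)$ for bounded
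$k$, on bounded time intervals we have
\[
 \partial_t\Xin=\Im\big(e^{i(\omega\cdot x-t)/\lambda}\,b(x-t\omega)\big)
 +O_{L^2}(\lambda).
\]
By nonstationary phase, $\partial_t\Xin$ decays rapidly in $|x|\le|t|/2$,
uniformly in $\lambda$. Together with its $L^2$ bound, this gives
$\|\la x\ra^{-1}\partial_t\Xin(t)\|_2\lesssim\la t\ra^{-1}$. Plancherel's theorem
and the resolvent estimate give
$\|\la x\ra^{-1}\partial_t(X-\Xin)\|_{L^2_{t,x}}\lesssim\lambda$. Averaging the
oscillation, we obtain
\begin{equation}\label{ray}
 \lim_{\lambda\to0}\mathcal J_q(X)[e]
 =\frac14\int|b(x)|^2\int_\R\partial_eW_q(x+t\omega)\,dt\,dx,
\end{equation}
uniformly for $|q|\le R$ and $|e|=1$.

\subsection{All directions are attained}
Fix such $q$ and $e$. By Proposition~\ref{p:geom}(iv) and the Fourier slice
theorem, there is a direction $\omega$ in which the line integrals of
$\partial_eW_q$ are not all zero. Their integral over all parallel lines
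vanishes, so one of them is positive. Concentrating $|b|^2$ at a point of that
line makes \eqref{ray} positive.

By continuity and compactness, finitely many pairs $(b_\nu,\omega_\nu)$ serve
for all $(q,e)$. We choose the $\lambda_\nu$ successively small, so that the
bands are disjoint and the resulting solutions $X_\nu$ satisfy
\[
 \max_\nu\mathcal J_q(X_\nu)[e]\ge c|e|\qquad(|q|\le R,\ e\in\C^N).
\]
The convex hull of the functionals $\mathcal J_q(X_\nu)$ then contains the ball
of radius $c$. For a real basis $(e_\beta)$ of $\C^N$, we can therefore write
\[
 g_q(\pm e_\beta,\cdot)=\sum_\nu c^\pm_{\nu\beta}\,\mathcal J_q(X_\nu),
 \qquad0\le c^\pm_{\nu\beta}\lesssim1 .
\]
For $z=\sum z_\beta e_\beta$, with positive and negative parts $z_\beta^\pm$, set
\[
 X_{q,z}=\sum_\nu\Big(\sum_\beta z_\beta^+c^+_{\nu\beta}
       +z_\beta^-c^-_{\nu\beta}\Big)^{1/2}X_\nu .
\]
Different bands are orthogonal in time, so the cross terms in $\mathcal J_q$
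vanish. This gives \eqref{impulse} and completes the proof.

\section{The radiation far from the vortices}\label{s:far}

Let $S^0$ and $\cN^0$ denote $S$ and $\cN$ with $\phi=1$ and $A=0$. The vacuum
equation is $(\Box+1)y+\cN^0(y)=0$. Its quadratic terms are of size $t^{-1}$
in $L^2$, and its cubic terms are of size $t^{-2}$. Since we need a source of
size $o(t^{-2})$, both have to be removed.

In this section $\|\cdot\|_2$, $\|\cdot\|_\infty$ and
$\|\cdot\|_{\loc}=\|\la x\ra^{-8}\cdot\|_\infty$ include all space-time
derivatives up to order $s+3$. We call a term \emph{negligible} if its
$L^1(I_j;H^{s-1})$ norm is $\lsa\eta_j^2$. Note that
\begin{equation}\label{ints}
 \int_{I_j}\ell\lesssim\eta_j,\qquad\int_{I_j}\ell^2\lesssim\eta_j^2,\qquad
 \int_{I_j}m^2\lesssim T_j^{-1},\qquad\int_{I_j}m^3\lesssim\eta_j^3 .
\end{equation}

\begin{lemma}[Corrected radiation]\label{l:far}
There are fields $y_2,y_3$, continuous in the controls, such that
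$y=S^0\chi+y_2+y_3$ satisfies, on $I_j$,
\begin{gather*}
 \|y\|_2+\int_{I_j}\|y\|_\infty\,dt=o(1),\qquad
 \|y\|_\infty+\|y_2+y_3\|_2\lsa m,\\
 \|\chi\|_{\loc}+\|S^0\chi\|_{\loc}\lsa\ell,\qquad\|y_2+y_3\|_{\loc}\lsa\ell^2 .
\end{gather*}
Moreover, $(\Box+1)(y_2+y_3)+\cN^0(y)$ is negligible.
\end{lemma}

\begin{proof}
\emph{Linear bounds.} If $\hat f\in C_c^\infty(|k|\ge2)$, the group speed of
$Y=e^{\pm it\la\nabla\ra}f$ exceeds $\frac12$. Stationary phase gives
\[
 \|Y\|_2\lesssim1,\qquad\|Y\|_\infty\lesssim\la t\ra^{-1},\qquad
 \|\la x\ra^{-4}Y\|_\infty\lesssim\la t\ra^{-4}.
\]
Summation over the packets gives the bounds for $\chi$ and $S^0\chi$. For the
two $o(1)$ bounds, we use that the $i$th packet carries only the factor
$\eta_i(\log i)^C$, whose sum over $i>j_0$ is $o(1)$. The packets centered at
the ends of $I_j$ contribute $\lsa j\eta_j$ to the time integral.

Let $y_1$ be $S^0\chi$ with the terms $X^{\loc}_i$ removed. Splitting the free
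waves into half-waves, we write $y_1=y^++y^-$. Here $\psi$ is treated as two
real components, and multilinear expressions are complexified. The function
$(\partial_t\mp i\la\nabla\ra)y^\pm$ is supported in $\bigcup\{|t-T_i|\le1\}$,
where it is Schwartz in $x$ and of size $\lsa\eta_i$.

We use multilinear Fourier multipliers with smooth symbols. After localization
to the frequency supports, their kernels are Schwartz. Thus they obey
H\"older's inequality with any one factor in $L^2$, also with polynomial
weights. The constants are powers of the logarithm of the largest packet index
involved, and they are harmless against the geometric decay of $\eta_i$. A
product that contains $(\partial_t\mp i\la\nabla\ra)y^\pm$ or an $X_i^{\loc}$ is
$\lsa\ell^2$, hence negligible. So we may replace $S^0\chi$ by $y_1$ in $\cN^0$,
and $\partial_ty^\pm$ by $\pm i\la\nabla\ra y^\pm$ in every product.

\emph{Quadratic terms.} The quadratic part of $\cN^0(y_1)$ is now a sum of
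multipliers $n_{\iota\iota'}(y^\iota,y^{\iota'})$, with $\iota,\iota'\in\{\pm\}$.
On such a product, $\Box+1$ has the symbol
\[
 \Omega_{\iota\iota'}=\la k+k'\ra^2-(\iota\la k\ra+\iota'\la k'\ra)^2
 =-1+2k\cdot k'-2\iota\iota'\la k\ra\la k'\ra .
\]
Since $\la k\ra\la k'\ra\ge1+|k||k'|$, we have $|\Omega_{\iota\iota'}|\ge1$.
Define $y_2$ by the symbols $-n_{\iota\iota'}/\Omega_{\iota\iota'}$. Then
\[
 \|y_2\|_2\lsa m,\qquad\|y_2\|_\infty\lsa m^2,\qquad\|y_2\|_{\loc}\lsa\ell^2 .
\]
Terms of order four and higher are $\lsa m^3$. By \eqref{ints}, the expression
$(\Box+1)y_2+\cN^0(y_1+y_2)$ equals a cubic multiplier $\mathsf C(y^+,y^-)$ up
to negligible terms.

\emph{Old packets.} Fix a small $\kappa>0$. Let $y^{\rm o}$ be the sum defining
$y_1$, with the $i$th packet multiplied by $\theta(tT_i^{-1/\kappa}-2)$. It
contains only outgoing waves with $T_i\le t^\kappa$, and
$\|y^\pm-y^{{\rm o},\pm}\|_2\lsa t^{-\kappa/2}$. Replacing $y^\pm$ by
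$y^{{\rm o},\pm}$ in $\mathsf C$ costs $t^{-\kappa/2}m^2$, which is negligible.

Put $\rho=(t^2-|x|^2)^{1/2}$ and $v=x/t$. Let $\mathcal S_l^n$ be the class of
functions $\rho^{-n}e^{il\rho}B(t,v)$, where $B$ is supported in
$\frac12\le|v|\le1-C(R_j)^{-3}$ and
\[
 |\partial_v^\beta B|\lsa t^{\kappa|\beta|},\qquad
 |(t\partial_t)^r\partial_v^\beta B|\lsa t^{\kappa|\beta|-\kappa/2}\quad(r\ge1),
\]
for the finitely many orders that we need. Such a function is $\lsa t^{-n}$ in
$\|\cdot\|_\infty$ and $\lsa t^{1-n}$ in $\|\cdot\|_2$. Stationary phase gives
\[
 e^{\pm it\la\nabla\ra}f=c_\pm t^{-1}e^{\pm i\rho}\la k\ra^2\hat f(k)
 +O\big(t^{-2}\la v\ra^{-2}\|\hat f\|_{C^{n_0}}\big),\qquad
 k=\frac{\mp v}{\sqrt{1-|v|^2}},
\]
for a fixed $n_0$, where the main term is zero for $|v|\ge1$. For an old
packet, each derivative of the factor $e^{\mp iT_i\la k\ra}$ costs
$T_i\le t^\kappa$. The operator $t\partial_t$ falls on the cutoff only when
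$T_i\asymp t^\kappa$, and then $\eta_i\lesssim t^{-\kappa/2}$. We take
$n_0\kappa\le\frac14$. Then $y^{{\rm o},\pm}$ belongs to $\mathcal S^1_{\pm1}$, up
to an error $\lsa t^{-7/4}$ in $\|\cdot\|_\infty$ and $\lsa t^{-3/4}$ in
$\|\cdot\|_2$.

The same expansion holds for spatial translates, with constants polynomial in
the translation. Integrating against the Schwartz kernel of $\mathsf C$, we find
that $\mathsf C(y^{{\rm o},+},y^{{\rm o},-})$ is a sum of elements of
$\mathcal S_l^3$ with $l=\pm1,\pm3$, up to a negligible error of size
$t^{-11/4}$.

\emph{Cubic terms.} In hyperbolic coordinates,
$\Box=\partial_\rho^2+2\rho^{-1}\partial_\rho-\rho^{-2}\Delta_{\mathbb H^2}$, and
$\rho\partial_\rho=t\partial_t$ at fixed $v$. Hence
\begin{align*}
 (\Box+1)(\rho^{-3}e^{il\rho}B)&=(1-l^2)\rho^{-3}e^{il\rho}B+\text{error},\\
 (\Box+1)(\rho^{-2}e^{\pm i\rho}B)&=\mp2i\rho^{-3}e^{\pm i\rho}B+\text{error}.
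\end{align*}
Both errors are $\lsa t^{-2-\kappa/2}$ in $H^{s-1}$, hence negligible. By the
second identity, there is $y_3'\in\mathcal S^2_1+\mathcal S^2_{-1}$ that cancels
the terms with $l=\pm1$.

This creates a new quadratic interaction between $y_3'$ and $y_1$. Its part
with $y_1-y^{\rm o}$ is $\lsa t^{-2-\kappa/2}$. Its part with $y^{\rm o}$ is, up
to a negligible error, a sum of elements of $\mathcal S^3_l$ with $l=0,\pm2$. By
the first identity, a sum $y_3''$ of elements of $\mathcal S^3_l$ cancels all
the terms with $l=0,\pm2,\pm3$.

Set $y_3=y_3'+y_3''$. Every other product that contains $y_3$ is
$\lsa m^2/t\lesssim m^3$. We have $\|y_3\|_2\lsa t^{-1}$ and
$\|y_3\|_\infty\lsa t^{-2}$. Since $y_3$ is supported in $|x|\ge t/2$, also
$\|y_3\|_{\loc}\lsa t^{-10}$. The construction respects complex conjugation, so
the components of $y_2$ and $y_3$ are real. This proves the lemma.
\end{proof}

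\section{The correction along an admissible path}\label{s:field}

Fix $n$. We call $(\xi,z)$ \emph{admissible} if $|z_j|\le4$ for $j_0<j<n$, and
if $\xi$ is $C^1$ on each $I_j\subset[T_{j_0},T_n]$, with
\[
 \xi(T_j)=q_j,\qquad|\xi'|\le d_j\ \text{ on }I_j .
\]
The derivative may jump at the times $T_j$. Since $|\xi|\le R_j$ on $I_j$, the
constants in Proposition~\ref{p:geom}(i) are $\lsa1$ there.

\subsection{The projected system}
Write $\dot\Pi=[D_t,\Pi]$, so that $\dot\Pi=\dot\Pi\Pi+\Pi\dot\Pi$. Define a
real-linear map $\Gamma=\Gamma(\xi,w)$ of $\C^N$ by $Z[\Gamma\xi']=-\Pi\dot\Pi w$,
and put $p=(1+\Gamma)\xi'$. We solve
\begin{equation}\label{proj}
 \begin{gathered}
 D_tw=\varpi-\dot\Pi w,\qquad
 D_t\varpi=-Lw-(1-\Pi)\cF-\dot\Pi\varpi,\\
 \cF=\cN(w)+Kw+(D_tZ)[p].
 \end{gathered}
\end{equation}
This is a semilinear wave system in $\cH$ that involves $\xi$ and $\xi'$ but
not $\xi''$. Since
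\[
 D_t(\Pi w)=\Pi\varpi+\dot\Pi(\Pi w),\qquad D_t(\Pi\varpi)=\dot\Pi(\Pi\varpi),
\]
it preserves the conditions $\Pi w=\Pi\varpi=0$. Under these conditions,
$D_tw+Z[\xi']=\varpi+Z[p]$. Consequently, \eqref{weq} holds if $p$ is continuous
and
\begin{equation}\label{ode}
 p'=f,\qquad\text{where}\quad Z[f]:=\dot\Pi\varpi-\Pi\cF .
\end{equation}

Let $J(a,\psi)=(a,\phi_\xi\psi)$, so that $JS^0=S_\xi$. With $y$ from
Lemma~\ref{l:far}, we prescribe
\[
 (w,\varpi)(T_n)=\big((1-\Pi)Jy,\ (1-\Pi)Jy_t\big)(T_n),
\]
and we put $\eps=(w-Jy,\varpi-Jy_t)$.

\begin{lemma}[Energy estimate]\label{l:energy}
For large $j_0$ and admissible $(\xi,z)$, the solution of \eqref{proj} exists on
$[T_{j_0},T_n]$, and $\|\eps\|_{\cH}\lsa\eta_j^2$ on $I_j$.
\end{lemma}

\begin{proof}
We argue backward in time under the assumption $\|\eps\|_{\cH}\le d_j$ on $I_j$.
Since $Lw=Mw$, we have
\[
 D_t\eps_1=\eps_2+r_1,\qquad D_t\eps_2=-M\eps_1+r_2,
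\]
where
\begin{align*}
 r_1&=-\dot\Pi w-[D_t,J]y,\\
 r_2&=-\mathcal R-\big(\cN(w)-\cN(Jy)\big)-\Pi Jy+\Pi\cF-Kw-(D_tZ)[p]
      -\dot\Pi\varpi-[D_t,J]y_t,\\
 \mathcal R&=Jy_{tt}+LJy+\cN(Jy).
\end{align*}
In $\cN(Jy)$ the time derivative is understood to be $Jy_t$.

The operators $\dot\Pi$, $[D_t,J]$, $K$ and $D_tZ$ have exponentially localized
coefficients of size $\lsa d_j$. Also $\Pi Jy=\Pi J(y_2+y_3)$ and
$\Pi Jy_t=\Pi J\partial_t(y_2+y_3)$, because $\Pi S=0$. By Lemma~\ref{l:far}, the
term $r_1$ and the last six terms of $r_2$ are $\lsa(\ell+d_j)^2$. Their integral
over $I_j$ is $\lsa\eta_j^2+T_jd_j^2\lesssim\eta_j^2$. For the same reason,
$\|\eps(T_n)\|_{\cH}\lsa\eta_n^2$.

Next, $LS=SH$ gives
\begin{align*}
 \mathcal R={}&S_\xi(\partial_t^2+H_\xi)\chi
   +J\big[(\Box+1)(y_2+y_3)+\cN^0(y)\big]\\
 &+\big(LJ-J(1-\Delta)\big)(y_2+y_3)+\big(\cN(Jy)-J\cN^0(y)\big).
\end{align*}
Each term on the second line contains $W$, $D_j\phi$ or a derivative of these,
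so it is $\lsa\ell^2$. The bracket is negligible by Lemma~\ref{l:far}. For the
first term,
\[
 (\partial_t^2+H_\xi)\chi=\sum_i\eta_i\,(W_{q_i}-W_\xi)\,X_i(t-T_i).
\]
For $i\in\{j,j+1\}$ we have $|\xi(t)-q_i|\le d_j|t-T_i|$, and the contribution to
$L^1(I_j;H^s)$ is $\lsa d_j\eta_j$. The other packets contribute
$\lsa T_j^{-3}$. Thus $\mathcal R$ is negligible.

The nonlinearity is a polynomial, at most linear in $D_\mu w$. The product
estimates, whose constants do not depend on $q$, give
\[
 \|\cN(w)-\cN(Jy)\|_{H^{s-1}}
 \le C\big(\|y\|_\infty+\|\eps\|_{\cH}\big)
      \big(\|\eps\|_{\cH}+\|\dot\Pi w\|_{H^{s-1}}\big),
\]
with $\|y\|_\infty$ as in Section~\ref{s:far}.

Set $\mathcal E^2=\la M^s\eps_1,\eps_1\ra+\la M^{s-1}\eps_2,\eps_2\ra$. By
Proposition~\ref{p:geom}(ii), $\mathcal E\asymp\|\eps\|_{\cH}$ with uniform
constants. The commutator $[D_t,M]$ has order one and size $\lsa d_j$. Hence
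\[
 |\mathcal E'|\le\beta\,\mathcal E+r,\qquad
 \int_{I_j}\beta\,dt=o(1),\qquad\int_{I_j}r\,dt\lsa\eta_j^2 .
\]
Here we used $\int_{I_j}\|y\|_\infty=o(1)$ and $(\log j)^CT_jd_j=o(1)$. By
Gronwall's inequality,
\[
 \sup_{I_j}\mathcal E\le\tfrac32\,\mathcal E(T_{j+1})+C(\log j)^C\eta_j^2 .
\]
Since $\eta_{j+1}^2\le\frac12\eta_j^2$, iteration gives $\mathcal E\lsa\eta_j^2$.
As $\eta_j^2=j^{-1/4}d_j$, this improves the assumed bound for large $j_0$. The
solution therefore continues to $T_{j_0}$.
\end{proof}

\subsection{Comparison with the packet force}
Define $f_j(t)\in\C^N$ by
\[
 g_{q_j}(f_j(t),e)=\frac12\int\partial_eW_{q_j}\,X_j(t)H_{q_j}X_j(t)\,dx,
\]
and put $f_{j_0}=f_n=0$. Then $|f_j(t)|\lsa\la t\ra^{-8}$, and
$\int_\R f_j=z_j$ for $j_0<j<n$ by \eqref{impulse}.

\begin{lemma}[Force estimate]\label{l:force}
On $I_j$ we have $|\Gamma|\lsa\eta_j$ and
\[
 \int_{I_j}\big|f-\eta_j^2f_j(t-T_j)-\eta_{j+1}^2f_{j+1}(t-T_{j+1})\big|\,dt
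 =o(1)\,\eta_j^2 .
\]
\end{lemma}

\begin{proof}
Tested against localized functions, $(w,\varpi)$ has size $\lsa\ell+d_j$, and
$(w-S_\xi\chi,\varpi-S_\xi\chi_t)$ has size $\lsa\ell^2+d_j$. This bounds
$\Gamma$. By \eqref{ode}, it also gives
\[
 \big\|Z[f]+\Pi\,\cN^{(2)}(S_\xi\chi)\big\|_2\lsa(\ell+d_j)(\ell^2+d_j).
\]
The integral of the right side is
$\lsa\eta_j^3+\eta_jd_j+T_jd_j^2\lesssim j^{-1/2}\eta_j^2$. We evaluate the main
term by \eqref{force}. For $i\in\{j,j+1\}$, replacing $\xi(t)$ by $q_i$ in the
square of the $i$th packet costs $\lsa d_j\eta_j^2$ after integration. Every
other product of two packets has a factor of local size $\lsa T_j^{-4}$.
\end{proof}

\section{Selection of the controls on finite intervals}\label{s:finite}

We prove Proposition~\ref{p:finite}. The admissible pairs form a nonempty
closed convex subset of $\prod_jC^1(I_j)\times(\C^N)^{n-j_0-1}$. Given one of
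them, we compute $f$ and $\Gamma$ from \eqref{proj}. On each $I_j$ we define
\[
 \hat p\,'=f,\qquad\hat\xi'=(1+\Gamma)^{-1}\hat p,\qquad
 \hat\xi(T_j)=q_j,\qquad\hat\xi(T_{j+1})=q_{j+1}.
\]
Since $\Gamma$ is small, the last condition determines the constant of
integration in $\hat p$. We then set
\[
 \hat z_j=z_j+\eta_j^{-2}\big(\hat p(T_j+)-\hat p(T_j-)\big),\qquad j_0<j<n .
\]

Let $V_j=(q_{j+1}-q_j)/T_j$, so that $|V_j|\le\eta_j^2$. By Lemma~\ref{l:force},
$\int_{I_j}|f|\lsa\eta_j^2$. Thus $|\hat p|+|\hat\xi'|\lsa\eta_j^2$ on $I_j$, and
$|\hat\xi'|\le d_j$ for large $j_0$. The mean of $\hat p$ over $I_j$ is
$V_j+o(1)\eta_j^2$. Lemma~\ref{l:force} also gives
\[
 \hat p(t)=\hat p(T_j+)+\eta_j^2\int_0^{t-T_j}f_j
   +\eta_{j+1}^2\int_{-\infty}^{t-T_{j+1}}f_{j+1}+o(1)\eta_j^2 .
\]
Averaging over $I_j$ and using the decay of $f_j$ and $f_{j+1}$, we find
\begin{align*}
 \hat p(T_j+)&=V_j-\eta_j^2\int_0^\infty f_j+o(1)\eta_j^2,\\
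 \hat p(T_{j+1}-)&=V_j+\eta_{j+1}^2\int_{-\infty}^0f_{j+1}+o(1)\eta_j^2 .
\end{align*}
Since $\int f_j=z_j$, the old control cancels:
\[
 \hat z_j=\eta_j^{-2}(V_j-V_{j-1})+o(1),\qquad|\hat z_j|\le3+o(1).
\]
So $(\hat\xi,\hat z)$ is admissible.

The map $(\xi,z)\mapsto(\hat\xi,\hat z)$ is continuous, by continuous dependence
for the semilinear system \eqref{proj} on a bounded interval. The functions
$\hat p$ and $\Gamma(\xi,w)$ have bounded time derivatives. Hence the
$\hat\xi'$ are equi-Lipschitz on each $I_j$, and the image is precompact.
Schauder's theorem gives a fixed point.

At the fixed point, $\hat p=(1+\Gamma)\xi'=p$ has no jumps and satisfies $p'=f$.
By \eqref{ode}, $w$ solves \eqref{weq}. The bounds \eqref{bounds} follow from
Lemmas~\ref{l:far} and~\ref{l:energy}. Finally,
$\xi''=(1+\Gamma)^{-1}(f-\Gamma'\xi')$ is a locally Lipschitz function of
$(\xi,\xi')$ and of $(w,\varpi)\in H^{s-1}\times H^{s-2}$. These arguments are
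Lipschitz in time, uniformly in $n$ on compact intervals. This gives the
$C^{2,1}$ bound.

\section{The global solution and the gauge condition}\label{s:global}

We prove Proposition~\ref{p:global}. Along a subsequence $n\to\infty$, each
control converges, and the curves converge in $C^2$ on compact intervals. The
fields $(w,D_tw)$ converge weakly in $\cH$ at each time, and strongly in lower
norms on compact sets. Since $\sum\eta_j(\log j)^C<\infty$, the sums $\chi$
converge as well. The limit solves \eqref{weq} and satisfies \eqref{bounds}.
Because $s\ge5$, it is a classical solution of \eqref{gf}.

It remains to show that $\cC=0$. Every configuration satisfies the identity
$\partial^\nu\bE_\nu=\Im(\bar\Phi\,\bE_\Phi)$. By \eqref{gf}, in the sense of
distributions,
\[
 \cC_{tt}+H_\xi\cC=(|\phi|^2-|\Phi|^2)\,\cC .
\]
Put $\mathcal G^2=\|\cC_t\|_2^2+\la H_\xi\cC,\cC\ra$. We have $H_\xi\ge c_N$,
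$\|\partial_tW_\xi\|_\infty\lsa d_j$ and $\int_{I_j}\|w\|_\infty=o(1)$. So
$\mathcal G$ changes by at most a factor $1+o(1)$ on each $I_j$.

Now let $t=\frac32T_j$, where $m\lesssim T_j^{-1}$. The field $S_\xi\chi$ has no
$a_0$ component and is annihilated by $G^*$. With $\tilde w=w-S_\xi\chi$, we
therefore have
\[
 \cC=-\partial_ta_0-G^*\tilde w,\qquad\|(\tilde w,D_t\tilde w)\|_{\cH}\lsa T_j^{-1}.
\]
The first component of \eqref{weq} is $\partial_t^2a_0=-Ha_0-(Kw)_0-\cN_0(w)$.
By \eqref{bounds}, this is $\lsa T_j^{-1}$ in $L^2$. Thus
$\mathcal G(\frac32T_j)\lsa2^{-j}$. For any fixed $t$ and large $j_0$, we conclude
that
\[
 \mathcal G(t)\le C\big(\tfrac32\big)^j(\log j)^C\,2^{-j}\longrightarrow0
 \qquad(j\to\infty).
\]
Hence $\cC\equiv0$, and \eqref{gf} reduces to \eqref{ah}.

\section{The obstruction to resolution}\label{s:obs}

Let $N\ge2$, and let $\gamma([T,\infty))$ be dense for every $T$. Suppose that
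\eqref{resolve} holds, with profiles in a compact set
$\mathcal K\subset C_0(\R^2)\setminus\{0\}$.

Fix $q\in\C^N$. By \eqref{shadow} and the surjectivity of $\sigma$, there are
times $t_k\to\infty$ with $\xi(t_k)\to q$. Then $1-|\Phi(t_k)|^2\to W_q$
uniformly. After passing to a subsequence, $n(t_k)$ is constant and
$U_{i,t_k}\to U_i\in\mathcal K$. Since the centers diverge from each other,
\eqref{resolve} gives
\[
 W_q(\cdot+x_i(t_k))\longrightarrow U_i\quad\text{in }L^2_{\loc}.
\]
As $U_i\ne0$ and $W_q$ vanishes at infinity, each sequence $x_i(t_k)$ is
bounded. So there is at most one center, and there is exactly one because
$W_q\ne0$. It follows that a translate of $W_q$ belongs to $\mathcal K$.

Take $P_q(x)=x^{N-1}(x-d)$ with $d>0$. Then $W_q(0)=W_q(d)=1$. Thus
$\mathcal K$ contains functions that equal one at two points arbitrarily far
apart. But the elements of a compact subset of $C_0(\R^2)$ are all smaller than
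$\frac12$ outside one ball. This contradiction completes the proof of
Theorem~\ref{main}.

\begin{thebibliography}{99}
\bibitem{Ag} S.~Agmon, \emph{Spectral properties of Schr\"odinger operators and
scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{2} (1975), 151--218.
\bibitem{AGMM} A.~Alonso-Izquierdo, W.~Garc\'ia Fuertes, N.~S. Manton and
J.~Mateos Guilarte, \emph{Spectral flow of vortex shape modes over the BPS
2-vortex moduli space}, J. High Energy Phys. (2024).
\bibitem{Bog} E.~B. Bogomolny, \emph{The stability of classical solutions},
Sov. J. Nucl. Phys. \textbf{24} (1976), 449--454.
\bibitem{BM} J.~Burzlaff and V.~Moncrief, \emph{The global existence of
time-dependent vortex solutions}, J. Math. Phys. \textbf{26} (1985), 1368--1372.
\bibitem{CHS} X.~Chen, J.~Holmer and S.~Shen, \emph{Radiation and persistent
shape dynamics for the five-dimensional energy-critical nonlinear wave
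equation}, arXiv:2611.17243.
\bibitem{CHS3} X.~Chen, J.~Holmer and S.~Shen, \emph{A counterexample to
fixed-profile soliton resolution for the three-dimensional quintic wave
equation}, arXiv:2611.17291.
\bibitem{EM} M.~Engelstein and D.~Mendelson, \emph{Non-uniqueness of bubbling
for wave maps}, Ars Inven. Anal. (2022), Paper No.~5.
\bibitem{GS} S.~Gustafson and I.~M. Sigal, \emph{Effective dynamics of magnetic
vortices}, Adv. Math. \textbf{199} (2006), 448--498.
\bibitem{Hor} L.~H\"ormander, \emph{Lectures on nonlinear hyperbolic
differential equations}, Springer, 1997.
\bibitem{JT} A.~Jaffe and C.~Taubes, \emph{Vortices and monopoles},
Birkh\"auser, 1980.
\bibitem{Jen} J.~Jendrej, \emph{Recent progress on the problem of soliton
resolution}, Eur. Math. Soc. Mag. (2025).
\bibitem{LPPSS} J.~L\"uhrmann, J.~M. Palacios, F.~Pusateri, W.~Schlag and
S.~Shahshahani, \emph{Asymptotic stability of the degree-one vortex in the
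abelian Yang--Mills--Higgs model}, arXiv:2608.10610.
\bibitem{Man} N.~S. Manton, \emph{A remark on the scattering of BPS monopoles},
Phys. Lett. B \textbf{110} (1982), 54--56.
\bibitem{Mar} Y.~Martel, \emph{Asymptotic $N$-soliton-like solutions of the
subcritical and critical generalized Korteweg--de Vries equations}, Amer. J.
Math. \textbf{127} (2005), 1103--1140.
\bibitem{Mer} F.~Merle, \emph{Construction of solutions with exactly $k$ blow-up
points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math.
Phys. \textbf{129} (1990), 223--240.
\bibitem{Sha} J.~Shatah, \emph{Normal forms and quadratic nonlinear
Klein--Gordon equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 685--696.
\bibitem{Stu} D.~Stuart, \emph{Dynamics of abelian Higgs vortices in the near
Bogomolny regime}, Comm. Math. Phys. \textbf{159} (1994), 51--91.
\bibitem{Tao} T.~Tao, \emph{Why are solitons stable?}, Bull. Amer. Math. Soc.
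\textbf{46} (2009), 1--33.
\bibitem{Tau} C.~H. Taubes, \emph{Arbitrary $N$-vortex solutions to the first
order Ginzburg--Landau equations}, Comm. Math. Phys. \textbf{72} (1980),
277--292.
\bibitem{Wei} E.~J. Weinberg, \emph{Multivortex solutions of the
Ginzburg--Landau equations}, Phys. Rev. D \textbf{19} (1979), 3008--3012.
\bibitem{Zh1} J.~Zhao, \emph{Convergence of the self-dual abelian Higgs gradient
flow}, arXiv:2603.24900.
\bibitem{Zh2} J.~Zhao, \emph{The Cauchy problem for Manton's
Chern--Simons--Schr\"odinger equation}, arXiv:2609.13096.
\end{thebibliography}
\end{document}
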